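# Inverse Spectral Problems for Potentials on Hyperbolic Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how far a smooth potential $q$ on a closed hyperbolic surface is fixed by the spectrum of $-\Delta+q$. The uniqueness theorem of Guillemin and Kazhdan for negatively curved surfaces assumes that distinct closed geodesics have distinct lengths, and no hyperbolic surface has that property. We show that on almost every hyperbolic surface the spectrum nevertheless determines every smooth potential up to isometry. For all but countably many surfaces on any Fenchel–Nielsen twist line we find all isospectral pairs. They come from Sunada's construction, and in genus $g$ an isospectral set has at most $84(g-1)$ elements. The proofs rest on a large family of closed geodesics whose lengths are repeated only for reasons of symmetry.

## §1. Introduction

Let $X=\Gamma\backslash\mathbb H$, $\Gamma\subset PSL(2,\mathbb R)$, be a closed oriented hyperbolic surface of genus $g\ge 2$. For a real-valued $q\in C^\infty(X)$ let
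$$\mu_1<\mu_2\le\mu_3\le\cdots$$
be the eigenvalues of $-\Delta+q$. The surface is known, and the problem is to find all potentials with these eigenvalues.

Guillemin and Kazhdan [GK] proved that on a closed surface of negative curvature there is only one, provided that the length spectrum is simple. That hypothesis excludes constant curvature altogether. Using trace identities of Horowitz [Ho], Randol [R] showed that the length spectrum of every hyperbolic surface has unbounded multiplicity. Our main result is that the conclusion still holds on almost all of these surfaces.

**Theorem 1.1.** *For each $g\ge2$ there is a countable union $\mathcal E$ of proper real-analytic subsets of Teichmüller space with the following property. Suppose that $X\notin\mathcal E$, that $q,\tilde q\in C^\infty(X)$, and that $-\Delta+q$ and $-\Delta+\tilde q$ have the same spectrum. Then*

*a) if $g\ge3$, $\tilde q=q$;*

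*b) if $g=2$, $\tilde q=q$ or $\tilde q=q\circ\iota$, where $\iota$ is the hyperelliptic involution.*

The set $\mathcal E$ is meager and has measure zero. It does not depend on the potentials, which need not be small, generic or analytic. Some exceptions are unavoidable, since Brooks [Br] used the method of Sunada [Su] to construct isospectral potentials that are not related by an isometry.

One generic parameter is enough for most of the argument. Let $c$ be a simple closed geodesic on $X$, and let $X_\tau$ be the surface obtained by cutting along $c$ and regluing with a left twist of length $\tau\in\mathbb R$.

**Theorem 1.2.** *Let $X$ and $c$ be arbitrary. For all but countably many $\tau$, every set of mutually isospectral smooth potentials on $X_\tau$ has at most $84(g-1)$ elements. In particular, every continuous isospectral family of potentials on $X_\tau$ is constant.*

Both theorems follow from an exact description of the isospectral sets. Write $\ell(\gamma)$ for the length of $\gamma\in\Gamma$ on $X$ and $\ell_\tau(\gamma)$ for its length on $X_\tau$. We use the condition

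**(T)** if $\ell(\gamma)=\ell(\delta)$, then $\ell_\tau(\gamma)=\ell_\tau(\delta)$ for all $\tau$.

Since $\Gamma$ is countable and lengths are real-analytic in $\tau$, all but countably many surfaces on each twist line satisfy (T).

Let $\mathcal C$ be the set of lifts of $c$ to $\mathbb H$, and let $\Gamma_0$ be the group of isometries of $\mathbb H$ preserving $\mathcal C$. We will see that it contains $\Gamma$ with finite index. Let $Q$ and $\tilde Q$ be the lifts of $q$ and $\tilde q$, and put $\Gamma_Q=\{h\in\Gamma_0:Q\circ h=Q\}$. Two subgroups of finite index in $\Gamma_Q$ are *almost conjugate* if each element of $\Gamma_Q$ fixes equally many cosets of the one and of the other.

**Theorem 1.3.** *Assume (T). Then $q$ and $\tilde q$ are isospectral if and only if there is an $h\in\Gamma_0$ such that $\tilde Q=Q\circ h$ and the groups $\Gamma$ and $h\Gamma h^{-1}$ are almost conjugate in $\Gamma_Q$.*

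We prove nothing about surfaces for which (T) fails for every $c$. In particular, we make no claim for arithmetic surfaces.

The plan of the proof comes from the work of Eskin and Ralston [ER] on rectangles. They write the wave trace as a sum over a group and expand each term by Hadamard's method. An irrationality condition on the sides ensures that terms which begin at the same time are related by symmetries. Information on the potential is then drawn from terms indexed by lattice vectors $Nd+e$, with $N$ large enough to avoid the exceptional vectors. The use of such sequences goes back to [ERT].

Here (T) replaces the irrationality condition, and the vectors $Nd+e$ become words
$$a^{n_1}u_1a^{n_2}\cdots u_{p-1}a^{n_p}u,$$
where $a$ represents $c$. Two new steps are needed. First, we show that the lengths of these words are repeated only through $\Gamma_0$ when $n$ avoids finitely many hyperplanes. Second, geodesics related by $\Gamma_0$ see different parts of the potential. We disentangle their contributions by induction on the degree of the wave invariants as polynomials in $Q$.

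The wave invariants are derived in §2. The words are constructed in §3–§4, and in §5 we show that there are enough of them. The theorems are proved in §6.

The theorem of [GK] was extended to higher dimensions by Croke–Sharafutdinov [CS]. There are related spectral results for connections by Cekić–Lefeuvre [CL] and for magnetic potentials by dos Santos Ferreira–Florentin [DF]. All of these assume a simple length spectrum. Without that assumption, isospectral sets of potentials on a surface are compact by Brüning [Brü]. We know of no hyperbolic surface on which they had all been shown to be finite. For $q=0$ and an unknown hyperbolic metric, generic uniqueness is due to Wolpert [W]; see also [BLS]. Coincidences of lengths that persist under deformation, and the use of twists to study them, appear in Leininger [Le] and McShane–Parlier [MP].

## §2. Fundamental Solutions and Wave Invariants

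Condition (T) is not used in this section. Let $E(t,x,y)$ be the forward fundamental solution of $\partial_t^2-\Delta+Q$ on $\mathbb H$. It is symmetric in $x$ and $y$ and vanishes for $d(x,y)>t$. Summing over $\Gamma$ gives the fundamental solution on $X$. Grouping the terms by conjugacy classes, we have, as distributions on $t>0$,
$$\sum_j\frac{\sin (t\sqrt{\mu_j})}{\sqrt{\mu_j}}=\int_XE(t,x,x)\,dx+\sum_{[\gamma]\ne1}\frac{D_\gamma(t)}{\operatorname{ind}\gamma},\qquad D_\gamma(t)=\int_{\langle\gamma\rangle\backslash\mathbb H}E(t,\gamma x,x)\,dx.\tag{1}$$
Here $\operatorname{ind}\gamma$ is the index of $\langle\gamma\rangle$ in its centralizer in $\Gamma$. The sum is locally finite, since $D_\gamma(t)=0$ for $t<\ell(\gamma)$.

There are no conjugate points, so Hadamard's construction is global on $\mathbb H$ (see [Hö, §17.4] and [Be]). It gives
$$E(t,x,y)\sim\sum_{\nu\ge0}c_\nu\, a_\nu(x,y)\,(t^2-d(x,y)^2)_+^{\nu-1/2},\tag{2}$$
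with universal constants $c_\nu>0$. The remainder has any prescribed number of derivatives once enough terms are taken. The coefficients are $a_0=(d/\sinh d)^{1/2}$ and
$$a_\nu(x,y)=a_0(x,y)\int_0^1s^{\nu-1}\,\frac{[(\Delta_x-Q)a_{\nu-1}](x_s,y)}{a_0(x_s,y)}\,ds,$$
where $x_s$, $0\le s\le1$, is the geodesic from $y$ to $x$. By induction, $a_\nu$ is a polynomial of degree at most $\nu$ in $Q$. Its part of degree $\nu$ is obtained by dropping $\Delta_x$ from the recursion, and equals
$$\frac{a_0(x,y)}{\nu!}\Big(-\int_0^1Q(x_s)\,ds\Big)^\nu.\tag{3}$$

Fix $\gamma\neq1$ and put $\ell=\ell(\gamma)$. Let $\theta$ be arc length along the axis of $\gamma$, and let $\rho$ be signed distance from the axis. The area element is $\cosh\rho\,d\rho\,d\theta$, and
$$\sinh\big(d(\gamma x,x)/2\big)=\cosh\rho\,\sinh(\ell/2).$$
We can therefore replace $\rho$ by a smooth coordinate $z$ with $d(\gamma x,x)^2=\ell^2+z^2$. Then $\cosh\rho\,d\rho=J(z)\,dz$, where $J>0$ depends only on $\ell$.

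Insert (2) in $D_\gamma$ and substitute $z=(t^2-\ell^2)^{1/2}z'$. This shows that $D_\gamma$ is smooth for $t>\ell$. Taylor expansion in $z$ gives its singularity at $t=\ell$:
$$D_\gamma(t)\sim\sum_{j\ge0}W_j(\gamma,Q)\,(t^2-\ell^2)_+^j,$$
$$W_j(\gamma,Q)=\sum_{\nu+i=j}c_{\nu i}\int_0^\ell\partial_z^{2i}\big[J(z)\,a_\nu(\gamma x,x)\big]_{z=0}\,d\theta,\qquad c_{\nu i}>0.$$
These formulas make sense for any smooth $\gamma$-invariant $Q$. Only the term $\nu=j$ can have degree $j$ in $Q$. Hence by (3)
$$W_j(\gamma,Q)=\kappa_j(\ell)\Big(\int_\gamma Q\Big)^j+\text{a polynomial of degree less than $j$ in $Q$},\qquad \kappa_j(\ell)\ne0,\tag{4}$$
where $\int_\gamma$ is the integral over one period of the axis. The symmetry of $E$ and its behavior under isometries $h$ give
$$W_j(\gamma^{-1},Q)=W_j(\gamma,Q),\qquad W_j(h\gamma h^{-1},Q)=W_j(\gamma,Q\circ h).\tag{5}$$

The first term on the right of (1) is smooth for $t>0$. We conclude that, for each $\ell>0$ and each $j$, the spectrum determines
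$$\sum_{[\gamma]:\ \ell(\gamma)=\ell}\frac{W_j(\gamma,Q)}{\operatorname{ind}\gamma}.\tag{6}$$

## §3. Chains and Twists

We need a standard way of computing lengths in Fenchel–Nielsen coordinates (compare [Bu]). Let $L$ be the length of $c$, let $C_*$ be the imaginary axis, and put
$$D(s)=\begin{pmatrix}e^{s/2}&0\\0&e^{-s/2}\end{pmatrix},\qquad R(d)=\begin{pmatrix}\cosh (d/2)&\sinh (d/2)\\ \sinh (d/2)&\cosh (d/2)\end{pmatrix}.$$
These are translations along $C_*$ and along the unit semicircle. We index rows and columns by $+1$ and $-1$.

A *chain of period $k$* for a hyperbolic element $\gamma\in PSL(2,\mathbb R)$ is a sequence of geodesics $C_i$, $i\in\mathbb Z$, with disjoint closures, which cross the axis of $\gamma$ in the order of their indices and satisfy $C_{i+k}=\gamma C_i$. We orient each $C_i$ towards the left of the axis.

Let $d_i>0$ be the length of the common perpendicular from $C_i$ to $C_{i+1}$. Let $s_i$ be the signed distance along $C_i$ from the foot of the incoming perpendicular to the foot of the outgoing one. Moving a frame along this broken path gives, for a suitable $\Phi\in PSL(2,\mathbb R)$,
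$$\gamma=\Phi\, D(s_1)R(d_1)\cdots D(s_k)R(d_k)\,\Phi^{-1},\qquad C_i=\Phi\, D(s_1)R(d_1)\cdots D(s_{i-1})R(d_{i-1})\,C_*\tag{7}$$
for $1\le i\le k+1$. Conversely, (7) defines a chain for any $\Phi$, any real $s_i$ and any $d_i>0$. Indeed, a matrix with positive entries maps the boundary arc $[0,\infty]$ into its interior, so the $C_i$ bound strictly nested half-planes.

To *twist* the chain by $x\in\mathbb R^k$ is to replace $s_i$ by $s_i+Lx_i$ in (7), keeping $\Phi$ and the $d_i$ fixed. If $T_i$ denotes translation by $L$ along $C_i$, the resulting element is
$$\gamma(x)=T_1^{x_1}\cdots T_k^{x_k}\,\gamma.\tag{8}$$
For $1\le i\le k$ the pair $(C_i,C_{i+1})$ is replaced by its image under $T_1^{x_1}\cdots T_i^{x_i}$. By (8), twisting a subchain has the same effect on $\gamma$ as twisting the whole chain with the remaining $x_i$ equal to zero.

Taking the trace in (7), with indices modulo $k$, we get
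$$2\cosh\frac{\ell(\gamma(x))}2=\sum_{\epsilon\in\{\pm1\}^k}K(\epsilon)\,e^{L\epsilon\cdot x/2},\qquad K(\epsilon)=\prod_{i=1}^ke^{\epsilon_is_i/2}R(d_i)_{\epsilon_i\epsilon_{i+1}}.\tag{9}$$
This is the partition function of a ferromagnetic Ising ring. All its coefficients are positive, and
$$\log K(\epsilon)=\text{const}+\frac12\sum_is_i\epsilon_i+\frac12\sum_i\epsilon_i\epsilon_{i+1}\log\coth\frac{d_i}2.\tag{10}$$

Distinct members of $\mathcal C$ have disjoint closures. Call a chain *admissible* if $\gamma\in\Gamma$ and all $C_i\in\mathcal C$. In that case $T_i\in\Gamma$. Call an admissible chain *full* if it contains every member of $\mathcal C$ that crosses the axis, or equivalently if no member of $\mathcal C$ separates two consecutive $C_i$. By (8) and the sentence following it, twisting by an integer vector preserves both properties.

For an admissible chain and integer $x$, formula (8) also shows the effect of renumbering the $C_i$ together with the $x_i$. A shift of the indices replaces $\gamma(x)$ by a conjugate in $\Gamma$. Reversing their order gives a chain for $\gamma^{-1}$ and replaces $\gamma(x)$ by a conjugate of $\gamma(x)^{-1}$.

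Finally, passing from $X$ to $X_\tau$ adds $\tau$ to every $s_i$ in a full chain and leaves the $d_i$ unchanged. So $\ell_\tau(\gamma)$ is given by (9) with all $x_i=\tau/L$. If $\gamma$ does not cross $c$, its length is constant.

**Lemma 3.1.** *Assume (T). If $\gamma$ crosses $c$ and $\ell(\delta)=\ell(\gamma)$, then $\delta$ crosses $c$, and the full chains of $\gamma$ and $\delta$ have the same values of*
$$k,\qquad \prod_{i=1}^k\cosh(d_i/2),\qquad \sum_{i=1}^k s_i .$$

*Proof.* The function $\ell_\tau(\delta)=\ell_\tau(\gamma)$ is unbounded, so $\delta$ crosses $c$. By (9), $2\cosh(\ell_\tau/2)$ is a Laurent polynomial in $e^{\tau/2}$. Its extreme terms are $\prod\cosh(d_i/2)\exp\big(\pm(k\tau+\sum s_i)/2\big)$, and these determine the three quantities. ∎

**Remark 3.2.** If the matrices in $\Gamma$ have algebraic entries, these Laurent polynomials have algebraic coefficients. Then $X_\tau$ satisfies (T) whenever $e^\tau$ is transcendental, for example for every rational $\tau\neq0$.

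## §4. Separation of Lengths

From now on we assume (T). Call $w\in\Gamma\setminus\{1\}$ *separated* if every element of $\Gamma$ of length $\ell(w)$ is conjugate in $\Gamma_0$ to $w$ or $w^{-1}$. In this section we construct separated elements.

We begin with the group $\Gamma_0$. The ordered pairs of members of $\mathcal C$ at a given positive distance form finitely many $\Gamma$-orbits, and only two isometries preserve both members of such a pair. Hence:

$(*)$ The isometries which map two given distinct members of $\mathcal C$ to members of $\mathcal C$ form finitely many cosets $\Gamma h$.

In particular $[\Gamma_0:\Gamma]<\infty$. Moreover, if $h\mathcal C\subset\mathcal C$, then by $(*)$ some positive power of $h$ lies in $\Gamma$, and so $h\in\Gamma_0$. Let $\Gamma_1\subset\Gamma$ be the intersection of the conjugates of $\Gamma$ in $\Gamma_0$. It is normal and of finite index in $\Gamma_0$.

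Conjugate $\Gamma$ so that $C_*\in\mathcal C$. Then $a=D(L)\in\Gamma$. Let $S$ be the semigroup of elements of $\Gamma$ represented by matrices with positive entries. These are the elements which map $[0,\infty]$ into $(0,\infty)$.

**Lemma 4.1.** *For each $\beta\in\Gamma\setminus\{1\}$ there is a $b\in S\cap\Gamma_1$ such that $b\beta^Mb\in S$ for all large $M$. Consequently $S$ generates $\Gamma$ and meets every coset of $\Gamma_1$ in $\Gamma$.*

*Proof.* The pairs of fixed points of elements of the cocompact group $\Gamma_1$ are dense in $\partial\mathbb H\times\partial\mathbb H$. Choose $b\in\Gamma_1$ with attracting point in $(0,\infty)$ and repelling point in $(-\infty,0)$, neither of them fixed by $\beta$.

Replace $b$ by a high power. Then $b\in S$, the arc $b[0,\infty]$ misses the repelling point of $\beta$, and $b$ maps the attracting point of $\beta$ into $(0,\infty)$. This gives the first assertion. For the other two, take consecutive values of $M$, and then take $M\equiv1$ modulo $[\Gamma:\Gamma_1]$. ∎

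We note that $\Gamma_0$ preserves orientation. Suppose that $h\in\Gamma_0$ reversed it, and take $w\in S\cap\Gamma_1$. Then $w$ and $hwh^{-1}\in\Gamma$ have the same length and opposite values of $\sum s_i$, so this sum vanishes by Lemma 3.1. The same would apply to $a^Nw$ with $N=[\Gamma:\Gamma_1]$. But the sum for $a^Nw$ is larger by $NL$, a contradiction.

**Lemma 4.2.** *There are $p\ge3$ and $u_1,\dots,u_{p-1}\in S$ such that any isometry which maps each of*
$$C_i=u_1\cdots u_{i-1}C_*,\qquad 1\le i\le p,$$
*to a member of $\mathcal C$ belongs to $\Gamma_0$.*

*Proof.* For any choice of $p\geq 3$ and of the $u_i$, these isometries form finitely many cosets $\Gamma h$ by $(*)$. Make the choice for which the number of cosets is least. Let $h$ be one of the isometries, and put $v=u_1\cdots u_{p-1}$.

Appending another element of $S$ cannot lower the number of cosets. Therefore $\Gamma hv$ belongs to
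$$F=\{\Gamma h':\ h'uC_*\in\mathcal C\text{ for all }u\in S\cup\{1\}\}.$$
This set is finite by $(*)$. For $u\in S$ we have $Fu\subset F$, and hence $Fu=F$. By Lemma 4.1, $F\gamma=F$ for every $\gamma\in\Gamma$. Thus $hv\gamma C_*\in\mathcal C$ for every $\gamma\in\Gamma$, which says that $h\mathcal C\subset\mathcal C$. ∎

The next lemma is an elementary special case of Laurent's theorem on exponential equations [La].

**Lemma 4.3.** *Let $\Lambda>1$, let $c_\alpha$ be finitely many nonzero real numbers, and let $e_\alpha$ be linear forms on $\mathbb R^M$ with integer coefficients. The integer zeros of $\sum c_\alpha\Lambda^{e_\alpha(z)}$ lie in finitely many affine subspaces, on each of which the sum vanishes identically.*

*Proof.* At an integer zero, split the sum into vanishing subsums that have no proper vanishing subsum. We claim that within these blocks the differences of the exponents are bounded independently of the zero.

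Otherwise there is a sequence of zeros with a common block in which the differences are unbounded. Divide that block by its largest power of $\Lambda$. Along a subsequence, each exponent is then either constant or tends to $-\infty$, and both cases occur. The terms with constant exponents form a proper vanishing subsum, which is a contradiction.

So there are finitely many possibilities for the blocks and the differences. Each possibility is a system of affine equations in $z$, and every block vanishes at every real solution of that system. ∎

Fix $u_1,\dots,u_{p-1}$ as in Lemma 4.2, and for $n\in\mathbb Z^p$ put
$$A_n=a^{n_1}u_1a^{n_2}\cdots u_{p-1}a^{n_p}\in S.$$

**Proposition 4.4.** *For each $u\in S$, the element $A_nu$ is separated for all $n\in\mathbb Z^p$ outside a finite union of affine hyperplanes.*

*Proof.* The geodesics $C_1,\dots,C_p$ of Lemma 4.2 extend to an admissible chain of period $p$ for $\gamma=A_0u$. By (8), $A_nu=\gamma(n)$.

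We first put the elements of length $\ell(\gamma(n))$ into finitely many families. The period $k$ and the distances $d_i$ of the full chain of $\gamma(n)$ do not depend on $n$. If $\ell(\delta)=\ell(\gamma(n))$, Lemma 3.1 shows that the full chain of $\delta$ has period $k$ and that its distances are bounded independently of $n$.

An integer twist of this chain brings all its $s_i$ into $[0,L)$. By (9) the resulting element of $\Gamma$ has bounded length, so it lies in one of finitely many conjugacy classes. Hence there is a finite list of elements $\beta\in\Gamma$ with numbered full chains, independent of $n$, such that $\delta$ is conjugate in $\Gamma$ to some $\beta(m)$ with $m\in\mathbb Z^k$.

For each $\beta$ in the list, apply Lemma 4.3 with $\Lambda=e^{L/2}$ to the equation
$$2\cosh\frac{\ell(\gamma(x))}2=2\cosh\frac{\ell(\beta(y))}2,\qquad (x,y)\in\mathbb R^p\times\mathbb R^k.\tag{11}$$
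Some of the resulting affine subspaces may fail to project onto $\mathbb R^p$. Their projections lie in finitely many hyperplanes, and we take $n$ outside these. Then $(n,m)$ lies in a subspace which does project onto $\mathbb R^p$. So there is an affine map $y(x)=Yx+y_0$, with $y(n)=m$, along which (11) holds for all real $x$.

Expand both sides by (9). The coefficients are positive, so no exponential can cancel. Hence
$$\{Y^{T}\eta:\eta\in\{\pm1\}^k\}=\{\pm1\}^p.$$
If a column of $Y$ had two nonzero entries, the corresponding coordinate of $Y^T\eta$ would take at least three values. Thus each column has exactly one nonzero entry, and that entry is $\pm1$. These entries lie in different rows, since all $2^p$ sign vectors occur. In particular $y_0=m-Yn$ is an integer vector.

Replace $\beta$ and its chain by their twists by $y_0$, and discard the members of the chain that correspond to zero rows of $Y$. We obtain an admissible chain $(C_j')$ of period $p$ for $\beta$, with parameters $d'_j$ and $s'_j$. Equation (11) now holds for
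$$y_j=\sigma_jx_{\pi(j)},$$
where $\pi$ is a permutation and $\sigma_j=\pm1$. The element $\delta$ is conjugate to $\beta(y(n))$.

Now compare the logarithms of the coefficients, using (10). The functions $1$, $\epsilon_i$ and $\epsilon_i\epsilon_j$, $i<j$, are linearly independent on $\{\pm1\}^p$. The quadratic terms give
$$\sum_i\epsilon_i\epsilon_{i+1}\log\coth\frac{d_i}2=\sum_j\sigma_j\sigma_{j+1}\,\epsilon_{\pi(j)}\epsilon_{\pi(j+1)}\log\coth\frac{d'_j}2,$$
where $d_i$ and $s_i$ now refer to the chain $(C_i)$ of period $p$. All these logarithms are positive and $p\ge3$. So $\pi$ is an automorphism of the cycle $1,2,\dots,p$, and all the $\sigma_j$ have a common value $\sigma$.

By renumbering the chain of $\beta$, and replacing $\delta$ by $\delta^{-1}$ if the order is reversed, we may assume that $\pi$ is the identity. Then (10) gives $d_j'=d_j$ and $s'_j=\sigma s_j$.

Reflection in the unit semicircle preserves $C_*$, commutes with $R(d)$, and conjugates $D(s)$ to $D(-s)$. So for either value of $\sigma$, formula (7) gives an isometry $h$ with
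$$hC_i=C_i'\quad(1\le i\le p),\qquad h\gamma(x)h^{-1}=\beta(\sigma x)\quad(x\in\mathbb R^p).$$
By Lemma 4.2, $h\in\Gamma_0$. Taking $x=n$ shows that $\delta^{\pm1}$ is conjugate in $\Gamma_0$ to $\gamma(n)$. ∎

## §5. Periods Along Separated Geodesics

We use the following theorem of Guillemin and Kazhdan ([GK]; see also [CS]), which makes no assumption on lengths: *a smooth function on a closed negatively curved surface is zero if its integral over every closed geodesic is zero.*

Fix $\gamma\in\Gamma$. Let $V$ be a nonzero finite-dimensional space of smooth real functions on $\mathbb H$ which are invariant under $\Gamma_1$ and $\gamma$. For $w\ne1$ in the group generated by $\Gamma_1$ and $\gamma$, define $P(w)\in V^*$ by
$$\langle P(w),f\rangle=\int_wf.$$

**Proposition 5.1.** *A polynomial on $V^*$ which vanishes at $P(w)$ for every separated $w\in\gamma\Gamma_1$ is identically zero.*

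*Proof.* Let $I(x,y)\in V^*$ denote integration over the geodesic segment from $x$ to $y$. For each $R$ there is a constant $K_R$ such that
$$|I(x,y)-I(x',y')|\le K_R\qquad\text{when }d(x,x')\le R\text{ and }d(y,y')\le R.\tag{12}$$
To see this, move one endpoint at a time. Two segments from a common point whose other endpoints are within $R$ approach each other exponentially as one moves back from those endpoints. The functions in $V$ are bounded and Lipschitz, so (12) follows.

Let $o$ be the point $i\in C_*$. For a fixed $\beta\in\Gamma_1\setminus\{1\}$, comparison with the axis gives
$$I(o,\beta^Mo)=MP(\beta)+O(1),\qquad M\ge1.\tag{13}$$

We need one more observation. Suppose that a product of elements of $S$ has its first factor $b$ and its last factor $b'$ in a fixed finite set. Its attracting point lies in $b[0,\infty]$, and its repelling point lies in $b'^{-1}[-\infty,0]$. These are compact subsets of $(0,\infty)$ and $(-\infty,0)$. So the axis of the product meets $C_*$ at a bounded distance from $o$.

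We claim that the vectors $P(w)$, $w\in S\cap\Gamma_1$, span $V^*$. Given $\beta\in\Gamma_1\setminus\{1\}$, choose $b$ as in Lemma 4.1. For large $M$ the observation applies to $b(b\beta^Mb)b\in S\cap\Gamma_1$. By (12) and (13),
$$P(b^2\beta^Mb^2)=I(b^{-2}o,\beta^Mb^2o)+O(1)=MP(\beta)+O(1).$$
Dividing by $M$, we see that the span contains every $P(\beta)$. A function in $V$ annihilated by the span therefore has zero integral over every closed geodesic of $\Gamma_1\backslash\mathbb H$, and so it is zero. This proves the claim.

Choose $\gamma_1,\dots,\gamma_r\in S\cap\Gamma_1$ so that the $P(\gamma_i)$ form a basis, and use this basis to identify $V^*$ with $\mathbb R^r$. By Lemma 4.1 we can fix $b_0\in S\cap\Gamma_1$ and $b_1\in S\cap A_0^{-1}\gamma\Gamma_1$. Let $N=[\Gamma:\Gamma_1]$. For $n\in N\mathbb Z^p$ and positive integers $m_1,\dots,m_r$, put
$$B_n=b_0A_nb_1,\qquad w_{n,m}=B_n\gamma_1^{m_1}\cdots\gamma_r^{m_r}.$$
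Both elements lie in $\gamma\Gamma_1$.

The axis of $w_{n,m}$ crosses, in order, the geodesics
$$C_*,\quad B_nC_*,\quad B_n\gamma_1^{m_1}C_*,\quad\dots,\quad w_{n,m}C_*.$$
Apply the observation to each cyclic permutation of the $r+1$ factors of $w_{n,m}$. It shows that the crossing points are at a bounded distance from $o$, $B_no$, $B_n\gamma_1^{m_1}o,\dots,w_{n,m}o$. Cutting the axis at these points and using (12) and (13), we obtain
$$|P(w_{n,m})-I(o,B_no)-m|\le K,\tag{14}$$
with $K$ independent of both $n$ and $m$.

Let $\Psi$ be a polynomial as in the statement, of degree at most $j$. No nonzero polynomial of degree at most $j$ vanishes on the grid $G=\{1,\dots,j+1\}^r$. This says that a certain matrix has full rank. It therefore remains true when each point of $G$ is moved by less than some $\varepsilon>0$.

Fix an integer $M>K/\varepsilon$. The element $w_{n,m}$ is conjugate in $\Gamma$ to $A_nu$ with $u=b_1\gamma_1^{m_1}\cdots\gamma_r^{m_r}b_0\in S$. Finitely many hyperplanes cannot cover $N\mathbb Z^p$. So Proposition 4.4 gives a single $n\in N\mathbb Z^p$ for which all the $w_{n,m}$, $m\in MG$, are separated.

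By (14), the polynomial $\xi\mapsto\Psi(I(o,B_no)+M\xi)$ has a zero within $\varepsilon$ of each point of $G$. Hence $\Psi=0$. ∎

## §6. The Isospectral Sets

We first evaluate (6) at the length of a separated element $w$. Put
$$\Omega(w)=\{\Gamma h\in\Gamma\backslash\Gamma_0:\ hwh^{-1}\in\Gamma\}.$$
This finite set depends only on the coset $w\Gamma_1$.

The map $\Gamma h\mapsto[hwh^{-1}]$ takes $\Omega(w)$ onto the set of conjugacy classes of $\Gamma$ that lie in the $\Gamma_0$-class of $w$. Its fibers are the orbits of the centralizer $Z$ of $w$ in $\Gamma_0$. The fiber through $\Gamma h$ has
$$[Z:Z\cap h^{-1}\Gamma h]=\frac{[Z:\langle w\rangle]}{\operatorname{ind}(hwh^{-1})}$$
elements.

The only other classes of length $\ell(w)$ lie in the $\Gamma_0$-class of $w^{-1}$. If this differs from the class of $w$, it contributes the same amount to (6), by (5). Thus (6) is a positive multiple, independent of $Q$, of
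$$\sum_{\Gamma h\in\Omega(w)}W_j(w,Q\circ h).\tag{15}$$
So (15) is a spectral invariant for every separated $w$.

**Proposition 6.1.** *If $q$ and $\tilde q$ are isospectral and $\gamma\in\Gamma$, then the lists of functions*
$$(Q\circ h)_{\Gamma h\in\Omega(\gamma)}\qquad\text{and}\qquad(\tilde Q\circ h)_{\Gamma h\in\Omega(\gamma)}$$
*agree up to order, with multiplicities.*

*Proof.* All these functions are invariant under $\Gamma_1$ and $\gamma$. Let $V$ be their span, which we may assume is nonzero. We show by induction on $j$ that
$$\sum_{\Omega(\gamma)}F(Q\circ h)=\sum_{\Omega(\gamma)}F(\tilde Q\circ h)\tag{16}$$
for every polynomial $F$ on $V$ of degree at most $j$. This is clear for $j=0$.

Assume it for degrees less than $j$, and let $w\in\gamma\Gamma_1$ be separated. By (15), equation (16) holds for $F=W_j(w,\cdot)$. The terms of lower degree in (4) cancel by the induction hypothesis. Hence the polynomial
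$$\Psi(\xi)=\sum_{\Omega(\gamma)}\langle\xi,Q\circ h\rangle^j-\sum_{\Omega(\gamma)}\langle\xi,\tilde Q\circ h\rangle^j$$
vanishes at $\xi=P(w)$. By Proposition 5.1, $\Psi=0$. The $j$-th powers of linear forms span the homogeneous polynomials of degree $j$, so the induction is complete.

Given a member of either list, choose $F$ to be $1$ at that point of $V$ and $0$ at the other points that occur. Then (16) says that its multiplicities in the two lists are equal. ∎

**Proof of Theorem 1.3.** Suppose that $q$ and $\tilde q$ are isospectral. Proposition 6.1 with $\gamma=1$ gives $\tilde Q=Q\circ h_0$ for some $h_0\in\Gamma_0$. Since $\tilde Q$ is $\Gamma$-invariant, the group $\Gamma'=h_0\Gamma h_0^{-1}$ lies in $\Gamma_Q$. Let $\chi$ and $\chi'$ be the permutation characters of the finite group $\Gamma_Q/\Gamma_1$ on the cosets of $\Gamma$ and $\Gamma'$.

For $\gamma\in\Gamma$, count the occurrences of $Q$ in the two lists of Proposition 6.1. In the first list they correspond to the cosets $\Gamma h$ with $h\in\Gamma_Q$ and $h\gamma h^{-1}\in\Gamma$. There are $\chi(\gamma)$ of these. In the second list, putting $h'=h_0h$, they correspond to the cosets $\Gamma'h'$ with $h'\in\Gamma_Q$ and $h'\gamma h'^{-1}\in\Gamma'$. There are $\chi'(\gamma)$ of these.

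Thus $\chi=\chi'$ on the conjugates of $\Gamma$, that is, on the support of $\chi$. Both characters are nonnegative, and both have mean value $1$ because the actions are transitive. So $\chi'$ vanishes off that support, and $\chi=\chi'$.

The converse is Sunada's argument [Su]. The isometry $h_0$ identifies $(X,\tilde q)$ with $\Gamma'\backslash\mathbb H$ carrying the potential $Q$. Each eigenspace of $-\Delta+Q$ on $\Gamma_1\backslash\mathbb H$ is a representation of $\Gamma_Q/\Gamma_1$. If $\chi=\chi'$, its subspaces fixed by $\Gamma$ and by $\Gamma'$ have the same dimension, by Frobenius reciprocity. ∎

**Proof of Theorem 1.2.** For all but countably many $\tau$ the surface $X_\tau$ satisfies (T), and we apply Theorem 1.3 to it. The function $Q\circ h$ depends only on $\Gamma h$, so an isospectral set has at most $[\Gamma_0:\Gamma]$ elements. By §4, $\Gamma_0$ is a cocompact Fuchsian group. Hurwitz's bound says that its quotient has area at least $\pi/21$. Since $X_\tau$ has area $4\pi(g-1)$, the index is at most $84(g-1)$. ∎

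**Proof of Theorem 1.1.** Fix the homotopy class of $c$. For each pair $\gamma,\delta$ whose length functions on Teichmüller space are not identical, include in $\mathcal E$ the proper analytic subset where they agree. Condition (T) holds outside the union of these sets.

It remains to determine $\Gamma_0$, which we do by a classical dimension count (compare [Gr]). Suppose that $\Gamma$ has index $d\ge2$ in a Fuchsian group whose quotient has genus $g_0$ and $e$ cone points. The Riemann–Hurwitz formula gives $2g_0-2+e/2\le(2g-2)/d$. The surfaces with an inclusion of this topological type form an analytic submanifold, a copy of the Teichmüller space of the quotient. Its dimension is
$$6g_0-6+2e\le\frac{8(g-1)}d+2-2g_0 .$$
This is less than $6g-6$ unless $g=2$, $d=2$ and $g_0=0$. There are countably many types of inclusion, and we add to $\mathcal E$ all the corresponding submanifolds of positive codimension.

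For $X\notin\mathcal E$ it follows that $\Gamma_0=\Gamma$ when $g\ge3$, and that $\Gamma_0/\Gamma\subset\{1,\iota\}$ when $g=2$. Theorem 1.3 now gives a) and b). ∎
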